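\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\aug}{\mathcal{I}_\Upsilon}
\newcommand{\eps}{\varepsilon}

\title{The Word Problem for One-Relator Solvable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct, for all $n\geq 2$ and $d\geq 3$, a group with $n$ generators and one defining relation in the variety of solvable groups of derived length at most $d$ whose word problem is unsolvable. This answers a question of Kargapolov. The isomorphism problem for such groups is unsolvable too, even when their profinite completions all agree. The proof uses a classical extension of the augmentation ideal, which also appears in Wykowski's work on free metabelian groups, together with a way of packing several module relations into one relator.
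\end{abstract}
\maketitle

\section{Introduction}
Can one always compute in a group that has only one defining relation? For ordinary presentations, a theorem of Magnus \cite{Magnus32} says that one can: the word problem is solvable. The same question arises in every variety of groups (see \cite{KS,Romankov} for surveys). Let $\Phi_n$ be the free group of rank $n$, let $\Phi_n^{(d)}$ be its $d$-th derived subgroup, and let $\ncl{r}$ be the normal closure of a word $r\in\Phi_n$. We call
\[
\Gamma_{n,d}(r)=\Phi_n\big/\Phi_n^{(d)}\ncl{r}
\]
a \emph{one-relator solvable group}. For $d\leq 2$ the number of relators is immaterial, since the work of Hall \cite{Hall54,Hall59} implies that every finitely generated metabelian group has solvable word problem. For larger $d$, finitely many relators can make the word problem unsolvable. This was shown by Remeslennikov \cite{Remeslennikov} in derived length five, and by Kharlampovich \cite{Kharlampovich} in derived length three with an absolutely finitely presented group. On the other hand, Romanovskii \cite{Romanovskii} extended the Freiheitssatz, which underlies the algorithm of Magnus, to one-relator solvable groups. The following question is recorded as \cite[Problem (S2)]{BMS} and \cite[Problem 3.16]{Kourovka}. To our knowledge it has remained open for every $d\geq 3$.

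\begin{question}[Kargapolov]\label{Q}
Does every one-relator solvable group $\Gamma_{n,d}(r)$ have solvable word problem?
\end{question}

We show that the answer is negative whenever the groups are not forced to be cyclic or metabelian.

\begin{theoremA}\label{ThmA}
For all $n\geq 2$ and $d\geq 3$, there is a word $r\in\Phi_n$ such that $\Gamma_{n,d}(r)$ has unsolvable word problem.
\end{theoremA}

In other words, membership in the third derived subgroup of an ordinary two-generator one-relator group can be undecidable. The same construction settles the isomorphism problem.

\begin{theoremA}\label{ThmB}
For all $n\geq 2$ and $d\geq 3$, there are a word $s\in\Phi_n$ and a computable sequence of words $s_1,s_2,\ldots\in\Phi_n$ with the following properties.
\begin{enumerate}
\item The profinite completion of each $\Gamma_{n,d}(s_i)$ is isomorphic to that of $\Gamma_{n,d}(s)$.
\item No algorithm decides, given $i$, whether $\Gamma_{n,d}(s_i)\cong\Gamma_{n,d}(s)$.
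\end{enumerate}
\end{theoremA}

Theorem~\ref{ThmB} should be compared with the unsolvability of the isomorphism problem for solvable groups with many relators \cite{KR,BGS}. The groups $\Gamma_{n,d}(s_i)$ that differ from $\Gamma_{n,d}(s)$ are not residually finite.

We use a classical construction, which Wykowski \cite{Wykowski}, building on Groves--Miller \cite{GM}, also used to prove that free metabelian groups are profinitely rigid. Given an extension $\Gamma$ of a group $\Upsilon$ by an abelian group $M_\Gamma$, one trades $M_\Gamma$ for the larger module $N_\Gamma=\Z[\Upsilon]\otimes_{\Z[\Gamma]}\mathcal I_\Gamma$. The problem then becomes one about projective modules over the group ring of $\Upsilon$. In \cite{Wykowski} the group $\Upsilon$ is free abelian, and rigidity follows because these modules are free.

We work one step further down the derived series, where the opposite happens. We choose $r$ so that $\Upsilon=\Gamma/\Gamma''$ resembles the lamplighter group $(\Z/2)\wr\Z^2$. The ring $\Z[\frac12][\Upsilon]$ then has many orthogonal idempotents, and hence many small projective modules. We split one such module off a free module and impose four relations on it. Suitable translates of these relations are separated by orthogonal idempotents, so their sum implies all four, and this sum is realised by a single relator. The four relations suffice to encode any two-dimensional subshift of finite type in the $3$-torsion of $N_\Gamma$. The theorems of Berger and Robinson on tilings then give both results for $(n,d)=(2,3)$, and an embedding gives the remaining cases.

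Several ingredients are borrowed. Encoding computation in a module is the mechanism behind the examples of \cite{Kharlampovich,BGS}. Reading the group ring of a lamplighter group as functions on a shift space, in order to prove undecidability, is an idea we take from Grabowski \cite{Grabowski}. Tilings were applied to membership problems in metabelian groups by Lohrey--Steinberg \cite{LS}, and non-overlapping markers are a standard tool of symbolic dynamics. The new step is the reduction to a single relator.

\section{Preliminaries}
This section recalls the module attached to a one-relator solvable group and the facts about tilings that we need.

\subsection{One-Relator Solvable Groups}
All modules are left modules, and $[g,h]=ghg^{-1}h^{-1}$. For an abelian group $M$, we write $T(M)$ for the subgroup of elements whose order is a power of $3$.

The \emph{Fox derivative} \cite{Fox} is the map $\partial\colon\Phi_n\to\Z[\Phi_n]^n$ which sends the free generators to the standard basis and satisfies $\partial(gh)=\partial g+g\,\partial h$. We use the same symbol after passing to a quotient of $\Phi_n$ or changing the coefficient ring. We have
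\begin{equation}\label{Eq::Comm}
\partial[g,h]=(1-ghg^{-1})\,\partial g+(g-[g,h])\,\partial h .
\end{equation}
We shall often use the fact that $1-g$ is not a zero divisor in a group ring if $g$ has infinite order. Indeed, an element annihilated by $1-g$ has finite support invariant under $g$.

\begin{theorem}[Magnus \cite{Magnus39}; cf.\ Theorem VI.6.3 in \cite{HS}]\label{Thm::Magnus}
Let $K$ be a normal subgroup of $\Phi_n$, let $\Upsilon=\Phi_n/K$, and let $\aug$ be the augmentation ideal of $\Z[\Upsilon]$. There is an exact sequence of $\Z[\Upsilon]$-modules
\[
0\to K/K'\xrightarrow{\ \partial\ }\Z[\Upsilon]^n\to\aug\to 0,
\]
where $\Upsilon$ acts on $K/K'$ by conjugation.
\end{theorem}

Now let $\Gamma=\Gamma_{n,d}(r)$ with $d\geq 2$. Put $K=\Phi_n^{(d-1)}\ncl{r}$, so that $\Upsilon=\Phi_n/K=\Gamma/\Gamma^{(d-1)}$, and define
\[
M_\Gamma=\Gamma^{(d-1)},\qquad N_\Gamma=\Z[\Upsilon]^n\big/\Z[\Upsilon]\,\partial r .
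\]
The latter is a presentation of the module $\Z[\Upsilon]\otimes_{\Z[\Gamma]}\mathcal I_\Gamma$ from the introduction.

\begin{lemma}\label{Lem::Crowell}
The Fox derivative induces an exact sequence of $\Z[\Upsilon]$-modules
\[
0\to M_\Gamma\to N_\Gamma\to\aug\to 0 .
\]
In particular, a word $w\in K$ is trivial in $\Gamma$ if and only if $\partial w\in\Z[\Upsilon]\,\partial r$, and $T(M_\Gamma)=T(N_\Gamma)$.
\end{lemma}
\begin{proof}
The subgroups $K$ and $\Phi_n^{(d-1)}$ agree modulo $\ncl{r}$, so $K'\ncl{r}=\Phi_n^{(d)}\ncl{r}$. Hence $M_\Gamma$ is the quotient of $K/K'$ by the submodule generated by $r$, and Theorem~\ref{Thm::Magnus} gives the sequence. The last assertion holds because $\aug$ is torsion-free.
\end{proof}

\subsection{Subshifts of Finite Type}
Let $\Omega=\{\pm1\}^{\Z^2}$, with the product topology and the shifts $(\sigma_p\omega)_q=\omega_{q+p}$. A point is \emph{periodic} if its orbit is finite. A clopen set $U\subseteq\Omega$ is always given by a finite window in $\Z^2$ and a list of patterns on it, and $\ell(U)$ denotes the size of the window. We take $\ell(\Omega)=0$. The \emph{subshift of finite type} forbidding $U$ is
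\[
\Sigma_U=\{\xi\in\Omega:\sigma_q\xi\notin U\text{ for all }q\in\Z^2\}.
\]

\begin{theorem}[Berger \cite{Berger}, Robinson \cite{Robinson}]\label{Thm::Tiles}
\leavevmode
\begin{enumerate}
\item No algorithm decides whether a finite set of Wang tiles can tile the plane.
\item Some finite set of Wang tiles can tile the plane, but has no doubly periodic tiling.
\item For some finite set of Wang tiles, no algorithm decides whether a given finite patch extends to a tiling of the plane.
\end{enumerate}
\end{theorem}

We need the usual binary form of these statements.

\begin{lemma}\label{Lem::SFT}
\leavevmode
\begin{enumerate}
\item There is a clopen set $U$ such that no algorithm decides, given a clopen set $C$, whether $C\cap\Sigma_U$ is empty.
\item There is a computable sequence of clopen sets $U_i$ such that no $\Sigma_{U_i}$ contains a periodic point, and no algorithm decides, given $i$, whether $\Sigma_{U_i}$ is empty.
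\end{enumerate}
\end{lemma}
\begin{proof}
Given tiles numbered $1,\ldots,t$, put $L=2t+3$. Encode tile $j$ by the $L\times L$ block with entries $+1$ at $(0,0)$, $(1,0)$ and $(2j+1,0)$, and $-1$ elsewhere. In an array of such blocks, two horizontally adjacent entries $+1$ occur only at the corner of a block. Let $U$ consist of the points whose restriction to $[0,3L)^2$ occurs in the code of no correctly tiled $4\times4$ square.

In a point of $\Sigma_U$, each $3L\times3L$ window determines a grid of blocks. Neighbouring windows share a complete block, so these grids agree. Any two adjacent blocks lie in a common window, so they match. Thus $\Sigma_U$ is exactly the set of translates of codes of tilings.

For (1), use the tiles of Theorem~\ref{Thm::Tiles}(3), and let $C$ be the cylinder set given by the code of a patch. For (2), enumerate all tile sets and encode the product of each with the tile set of Theorem~\ref{Thm::Tiles}(2).
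\end{proof}

\section{Packing Relations into One Relator}\label{Sec::Pack}
In this section we attach to every clopen set $U$ a group $\Gamma_{2,3}(r_U)$ which encodes $\Sigma_U$. Let $\Phi$ be the free group on $x,y$, let $c=[x,y]$, and put
\[
\Upsilon=\Phi\big/\Phi''\ncl{c^2},\qquad R=\Z[\Upsilon],\qquad S=\Z[\tfrac12][\Upsilon].
\]
All our relators lie in the coset $c^2\Phi''$, so the groups they define have the same maximal metabelian quotient $\Upsilon$. The two coordinates of the Fox derivative of $c$ are
\begin{equation}\label{Eq::dc}
\partial_xc=1-xyx^{-1},\qquad \partial_yc=x-c .
\end{equation}
The $\Z[\Z^2]$-module $\Phi'/\Phi''$ is generated by $c$, and it is free on $c$ by (\ref{Eq::dc}). Hence $A=\Upsilon'$ is an elementary abelian $2$-group with basis
\[
c_p=x^iy^j\,c\,y^{-j}x^{-i},\qquad p=(i,j)\in\Z^2 .
\]
Sending $c_p$ to the function $\omega\mapsto\omega_p$ identifies $B=\Z[\frac12][A]$ with the ring of locally constant functions $\Omega\to\Z[\frac12]$. If $g\in\Upsilon$ has image $p$ in $\Upsilon/A=\Z^2$, then
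\[
gbg^{-1}=b\circ\sigma_p\qquad(b\in B).
\]
If $b$ is integer-valued and depends on $\ell$ coordinates, then $2^\ell b\in\Z[A]$.

Call $\omega\in\Omega$ \emph{marked} if its restriction to the $7\times7$ square $[-3,3]^2$ satisfies
\[
\omega_{(0,1)}=+1,\qquad \omega_{(0,-1)}=\omega_{(1,-1)},\qquad \omega_p=-1\text{ at the other $46$ positions}.
\]
The first entry is a marker, and the repeated entry stores one bit. Let $\eps\in B$ be the indicator function of the marked points. Define $X=x^7$, $Y=y^7$, and the idempotents
\[
\eps_i=x^i\eps x^{-i},\qquad e=\eps\cdot(X^{-1}\eps X)\cdot(Y^{-1}\eps Y).
\]
With $\nu=2^{49}$, both $\nu\eps_i$ and $\nu^3e$ belong to $R$.

Let $\pi\colon\Omega\to\Omega$ read the stored bits, so that $\pi(\omega)_q=\omega_{7q+(0,-1)}$. For $\xi\in\Omega$, let $\kappa(\xi)$ be the unique point such that $\pi\kappa(\xi)=\xi$ and all the points $\sigma_{7q}\kappa(\xi)$ are marked. Then $\pi\sigma_{7q}=\sigma_q\pi$ and $\kappa\sigma_q=\sigma_{7q}\kappa$. For a clopen set $U$, let $\chi_U\in B$ be the indicator function of $\pi^{-1}(U)$. The four relations to be imposed are
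\[
\rho_0=3e,\qquad \rho_1=(X-1)e,\qquad \rho_2=(Y-1)e,\qquad \rho_3=\chi_Ue .
\]

\begin{lemma}\label{Lem::Marker}
The following identities hold.
\begin{enumerate}
\item $c_{(j,0)}e=-e$ for $|j|\leq3$, and $ex^je=0$ for $1\leq|j|\leq3$.
\item $\eps_i\,\partial(c^2)=0$ in $S^2$ for $0\leq i\leq3$.
\item For $0\leq i,j\leq3$, the product $\eps_i\,x^j\rho_j$ equals $x^j\rho_j$ if $i=j$, and is zero otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
On the support of $\eps_i$ we have $\omega_{(i,1)}=+1$, while $\omega_{(j,1)}=-1$ for $1\leq|i-j|\leq3$ and $\omega_{(j,0)}=-1$ for $|i-j|\leq3$. Therefore
\[
\eps_i\eps_j=0\quad(1\leq|i-j|\leq3),\qquad c_{(j,0)}\eps_i=-\eps_i\quad(|i-j|\leq3).
\]
Since $e=\eps e=e\eps$ and $x^j\eps=\eps_jx^j$, this gives (1). It also gives (2), because $\partial(c^2)=(1+c)\partial c$.

Next, $\eps Xe=X(X^{-1}\eps X)e=Xe$, and likewise $\eps Ye=Ye$. So $\eps\rho_j=\rho_j$ for every $j$. Hence $\eps_ix^j\rho_j=\eps_i\eps_jx^j\rho_j$, and (3) follows.
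\end{proof}

Consider the modules
\[
V=Se\big/(S\rho_0+S\rho_1+S\rho_2),\qquad V_U=V/S\chi_Uv,
\]
where $v$ denotes the image of $e$ in either of them. Both are annihilated by $3$, so their $R$-submodules and $S$-submodules coincide.

\begin{lemma}\label{Lem::V}
Let $U$ and $C$ be clopen sets.
\begin{enumerate}
\item The element $\chi_Cv$ vanishes in $V_U$ if and only if $C\cap\Sigma_U=\emptyset$.
\item If $\Sigma_U$ contains no periodic point, then $V_U$ has no non-zero finite quotient module.
\end{enumerate}
\end{lemma}
\begin{proof}
The generator $v\in V_U$ is fixed by $X$ and $Y$ and killed by $\chi_U$. Conjugating $\chi_U$ by $X^{q_1}Y^{q_2}$, we find that
\begin{equation}\label{Eq::Translates}
\chi_{\sigma_q^{-1}U}\,v=0\qquad\text{for all }q\in\Z^2 .
\end{equation}
If $C\cap\Sigma_U=\emptyset$, then by compactness finitely many of the sets $\sigma_q^{-1}U$ cover $C$. So $\chi_C$ lies in the ideal of $B$ generated by the $\chi_{\sigma_q^{-1}U}$, and $\chi_Cv=0$.

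For the converse, let $\Upsilon_0\leq\Upsilon$ be the preimage of $7\Z^2$. This group is obtained from $A$ by adjoining $X$ and $Y$, subject to their conjugation action on $A$ and the relation
\begin{equation}\label{Eq::Holonomy}
[X,Y]=\prod_{p\in[0,6]^2}c_p .
\end{equation}
Let $W$ be the group of locally constant functions $\Sigma_U\to\F_3$, and set
\[
a\cdot h=(a\circ\kappa)\,h\quad(a\in A),\qquad X\cdot h=h\circ\sigma_{(1,0)},\qquad Y\cdot h=h\circ\sigma_{(0,1)}.
\]
The conjugation relations hold because $\kappa\sigma_q=\sigma_{7q}\kappa$. On $[0,6]^2$, the point $\kappa(\xi)$ has one marker $+1$, two entries $\xi_{(0,1)}$ at the positions $(0,6)$ and $(1,6)$, and $46$ entries $-1$. Their product is $1$, so both sides of (\ref{Eq::Holonomy}) act trivially. Thus $W$ is an $\F_3[\Upsilon_0]$-module.

The constant function $1\in W$ is fixed by $e$, $X$ and $Y$, and killed by $3$ and $\chi_U$. Hence $v\mapsto1\otimes1$ defines a homomorphism
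\[
V_U\to\F_3[\Upsilon]\otimes_{\F_3[\Upsilon_0]}W .
\]
It sends $\chi_Cv$ to $1\otimes h$, where $h$ is the indicator function of $C\cap\Sigma_U$. This is non-zero if $C\cap\Sigma_U\neq\emptyset$, which proves (1).

For (2), let $Z$ be a non-zero finite quotient of $V_U$. The group $A$ acts on the $\F_3$-space $Z$ by commuting involutions. So $Z=\bigoplus_{\omega\in\Omega}Z_\omega$, where $b\in B$ acts on $Z_\omega$ as the scalar $b(\omega)$. The finite set of $\omega$ with $Z_\omega\neq0$ is shift-invariant, so it consists of periodic points. Choose $\omega$ such that the image of $v$ has a non-zero component in $Z_\omega$. By (\ref{Eq::Translates}), the periodic point $\pi(\omega)$ lies in none of the sets $\sigma_q^{-1}U$. It therefore belongs to $\Sigma_U$.
\end{proof}

Next we find the projective module $Se$ as a direct summand of $S^2$. Put
\[
m=[c,\,xcx^{-1}]\in\Phi'',\qquad \mu=\tfrac12\,e\,\partial m\in S^2,
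\]
and define $\theta\colon S^2\to Se$ by $\theta(a,b)=be$.

\begin{lemma}\label{Lem::Split}
We have $\theta(\mu)=e$ and $\theta(\partial(c^2))=0$. Moreover, $S^2/S\,\partial(c^2)$ has no element of order $3$.
\end{lemma}
\begin{proof}
Write $c_1=xcx^{-1}$. As $c$ and $c_1$ commute in $\Upsilon$, equation (\ref{Eq::Comm}) gives $\partial m=(1-c_1)\partial c+(c-1)\partial c_1$. By Lemma~\ref{Lem::Marker}(1), it follows that $\mu=e(\partial c-\partial c_1)$. Now $\partial_yc_1=x\,\partial_yc$, and $(\partial_yc)e=(x-c)e=(x+1)e$. Using Lemma~\ref{Lem::Marker}(1) again,
\begin{align*}
\theta(\mu)&=e(1-x)(1+x)e=e-ex^2e=e,\\
\theta(\partial(c^2))&=(1+c)(x+1)e=x(1+c_{(-1,0)})e+(1+c)e=0 .
\end{align*}

Finally, suppose that $3\zeta=a(1+c)\partial c$ with $\zeta\in S^2$ and $a\in S$. The first coordinate shows that $a(1+c)(1-xyx^{-1})$ vanishes in $\F_3[\Upsilon]$. Since $y$ has infinite order, $a(1+c)=3a'$ for some $a'\in S$. As $S$ is additively torsion-free, we obtain $a'c=a'$ and $\zeta=a'\partial c=\frac12a'\,\partial(c^2)$.
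\end{proof}

We can now write down the relators. For $f=\sum_in_ig_i\in R$, with the $g_i$ given as words in $x$ and $y$, let
\[
m(f)=\prod_ig_im^{n_i}g_i^{-1}\in\Phi''.
\]
Then $\partial\,m(f)=f\,\partial m$ in $R^2$. For a clopen set $U$, define
\begin{align*}
r_0&=c^2\cdot m\big(\nu^3(\rho_0+x\rho_1+x^2\rho_2)\big),\\
w_U&=m\big(2^{\ell(U)}\nu^4\chi_Ue\big),\\
r_U&=r_0\cdot x^3w_Ux^{-3}.
\end{align*}
The words $w_U$ and $r_U$ can be computed from $U$. Write $\Gamma_0=\Gamma_{2,3}(r_0)$ and $\Gamma_U=\Gamma_{2,3}(r_U)$. Putting $z=\nu^4e\,\partial m\in R^2$, we have
\[
\partial w_U=2^{\ell(U)}\chi_Uz,\qquad \partial w_\Omega=z .
\]
Lemma~\ref{Lem::Marker} recovers the separate relations from their sum:
\begin{equation}\label{Eq::Unpack}
\eps_i\,\partial r_0=\eps_i\,\partial r_U=\nu^3x^i\rho_i\,\partial m\quad(i=0,1,2),\qquad \eps_3\,\partial r_U=x^3\,\partial w_U .
\end{equation}
Taking $i=0$ and multiplying by $\nu$ gives
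\begin{equation}\label{Eq::Three}
3z=(\nu\eps)\,\partial r_0=(\nu\eps)\,\partial r_U,\qquad\text{where }\nu\eps\in R .
\end{equation}

\begin{proposition}\label{Prop::Torsion}
There is an isomorphism of $R$-modules $T(N_{\Gamma_0})\cong V$ which sends the class of $z$ to $-v$.
\end{proposition}
\begin{proof}
Since $\rho_i=\rho_ie$, we have $\rho_i\,\partial m=2\rho_i\mu$. So (\ref{Eq::Unpack}) shows that $\rho_0\mu,\rho_1\mu,\rho_2\mu$ lie in $S\,\partial r_0$. By the definition of $r_0$, it follows that
\[
S\,\partial r_0=S\,\partial(c^2)+S\rho_0\mu+S\rho_1\mu+S\rho_2\mu .
\]
By Lemma~\ref{Lem::Split}, the map $a\mapsto a\mu$ from $Se$ to $S^2$ is a section of $\theta$. Thus $S^2=S\mu\oplus\ker\theta$ with $S\mu\cong Se$, and $\partial(c^2)$ lies in the second summand. Therefore
\[
N_{\Gamma_0}[\tfrac12]=S^2/S\,\partial r_0\cong V\oplus P,\qquad P=\ker\theta\big/S\,\partial(c^2),
\]
and $T(P)=0$ by Lemma~\ref{Lem::Split}.

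The kernel of $N_{\Gamma_0}\to N_{\Gamma_0}[\frac12]$ consists of elements of $2$-power order. So this map embeds $T(N_{\Gamma_0})$ in $T(V\oplus P)=V$. The class of $z$ lies in $T(N_{\Gamma_0})$ by (\ref{Eq::Three}). As $z=2^{197}\mu$, its image is $2^{197}v=-v$, which generates $V$ over $R$. Hence the embedding is onto.
\end{proof}

Inverting $2$ is not allowed in the group itself. The next lemma shows that the relation $\rho_0$ makes it unnecessary.

\begin{lemma}\label{Lem::Absorb}
We have $R\,\partial r_U=R\,\partial r_0+R\,\partial w_U$. Consequently $\Gamma_U=\Gamma_0/\ncl{w_U}$ as quotients of $\Phi$.
\end{lemma}
\begin{proof}
The left-hand side is contained in the right-hand side, since $\partial r_U=\partial r_0+x^3\partial w_U$. By (\ref{Eq::Unpack}) and (\ref{Eq::Three}),
\[
\nu\,\partial w_U=x^{-3}(\nu\eps_3)\,\partial r_U,\qquad 3\,\partial w_U=(2^{\ell(U)}\chi_U)(\nu\eps)\,\partial r_U,
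\]
and all the coefficients lie in $R$. As $\nu$ is coprime to $3$, we get $\partial w_U\in R\,\partial r_U$, and hence also $\partial r_0\in R\,\partial r_U$. The statement about groups follows from Lemma~\ref{Lem::Crowell}.
\end{proof}

The results of this section are summarised as follows.

\begin{proposition}\label{Prop::Main}
Let $U$ be a clopen set.
\begin{enumerate}
\item For every clopen set $C$, the word $w_C$ is trivial in $\Gamma_U$ if and only if $C\cap\Sigma_U=\emptyset$.
\item The normal closure of $w_\Omega$ in $\Gamma_U$ is $T(\Gamma_U'')$, and $\Gamma_U/\ncl{w_\Omega}=\Gamma_\Omega$ as quotients of $\Phi$.
\item If $\Sigma_U$ contains no periodic point, then $w_\Omega$ is trivial in every finite quotient of $\Gamma_U$.
\end{enumerate}
\end{proposition}
\begin{proof}
The isomorphism of Proposition~\ref{Prop::Torsion} sends the class of $\partial w_C$ to $\pm\chi_Cv$. By Lemma~\ref{Lem::Absorb}, the module $N_{\Gamma_U}$ is therefore the quotient of $N_{\Gamma_0}$ by the submodule $S\chi_Uv$ of $T(N_{\Gamma_0})=V$. With Lemma~\ref{Lem::Crowell}, this gives
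\[
T(\Gamma_U'')=T(N_{\Gamma_U})\cong V_U,\qquad w_C\mapsto\pm\chi_Cv .
\]
Now (1) is Lemma~\ref{Lem::V}(1). The word $w_\Omega$ corresponds to a generator of $V_U$, which is the first claim of (2). For the second, $w_U$ lies in the normal closure of $w_\Omega$ in $\Gamma_0$. So Lemma~\ref{Lem::Absorb} gives
\[
\Gamma_U/\ncl{w_\Omega}=\Gamma_0/\ncl{w_U,w_\Omega}=\Gamma_0/\ncl{w_\Omega}=\Gamma_\Omega .
\]
Finally, the image of $T(\Gamma_U'')$ in a finite quotient of $\Gamma_U$ is a finite quotient module of $V_U$. Thus (3) follows from Lemma~\ref{Lem::V}(2).
\end{proof}

\section{Raising the Derived Length}\label{Sec::Raise}
We now embed the groups of Section~\ref{Sec::Pack} in one-relator solvable groups of larger rank and derived length. Fix $n\geq2$ and write $\Pi_k=\Phi_n/\Phi_n^{(k)}$. Let $u_0$ and $u_1$ be the first two free generators of $\Phi_n$, and define
\[
u_{j+1}=[u_{j-1},u_j]\qquad(j\geq1).
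\]
By induction, $u_{2k}$ and $u_{2k+1}$ lie in $\Phi_n^{(k)}$.

\begin{lemma}\label{Lem::Indep}
Let $\Pi$ be a quotient of $\Phi_n$ in which $u_1,\ldots,u_j$ have infinite order. Then $\partial u_j$ and $\partial u_{j+1}$ are linearly independent over $\Z[\Pi]$, and their reductions are linearly independent over $\F_3[\Pi]$.
\end{lemma}
\begin{proof}
For $j=0$ they are distinct basis vectors. Let $j\geq1$, and suppose that $a\,\partial u_j+b\,\partial u_{j+1}=0$ over either ring. By (\ref{Eq::Comm}), this is a linear relation between $\partial u_{j-1}$ and $\partial u_j$, in which the coefficient of $\partial u_{j-1}$ is $b(1-u_{j-1}u_ju_{j-1}^{-1})$. By induction this coefficient vanishes. Since $u_j$ has infinite order, $b=0$. The inductive hypothesis then gives $a=0$.
\end{proof}

\begin{lemma}\label{Lem::Free}
For every $k\geq0$, the elements $u_{2k}$ and $u_{2k+1}$ generate a free abelian subgroup of rank two in $\Phi_n^{(k)}/\Phi_n^{(k+1)}$. For $k\geq1$, the element $u_{2k}$ has zero annihilator in this $\Z[\Pi_k]$-module.
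\end{lemma}
\begin{proof}
The case $k=0$ is clear. Let $k\geq1$. By induction, $u_1,\ldots,u_{2k-1}$ have infinite order in $\Pi_k$. Lemma~\ref{Lem::Indep} shows that $\partial u_{2k}$ has zero annihilator in $\Z[\Pi_k]$, and so does $u_{2k}$ by Theorem~\ref{Thm::Magnus}. In module notation $u_{2k+1}=(u_{2k-1}-1)\cdot u_{2k}$. The first claim follows because $1$ and $u_{2k-1}-1$ are linearly independent over $\Z$.
\end{proof}

Given $d\geq3$, put $k=d-3$ and define
\[
\iota\colon\Phi\to\Phi_n,\qquad x\mapsto u_{2k},\quad y\mapsto u_{2k+1}.
\]
Then $\iota(c)=u_{2k+2}$, and $\iota(\Phi^{(j)})\leq\Phi_n^{(k+j)}$ for all $j$. In particular, $\iota$ induces a homomorphism $\Gamma_{2,3}(r)\to\Gamma_{n,d}(\iota(r))$ for every $r\in\Phi$.

\begin{proposition}\label{Prop::Raise}
Let $r\in c^2\Phi''$, and put $\Gamma=\Gamma_{2,3}(r)$ and $\Delta=\Gamma_{n,d}(\iota(r))$. The homomorphism $\Gamma\to\Delta$ is injective, and $T(\Delta^{(d-1)})=0$ if and only if $T(\Gamma'')=0$.
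\end{proposition}
\begin{proof}
As $\iota(\Phi'')\leq\Phi_n^{(k+2)}$, we have
\[
\widetilde\Upsilon:=\Delta/\Delta^{(d-1)}=\Phi_n\big/\Phi_n^{(k+2)}\ncl{u_{2k+2}^2},
\]
and this group maps onto $\Pi_{k+1}$.

We first show that $\Upsilon\to\widetilde\Upsilon$ is injective. By Lemma~\ref{Lem::Free}, the map $\iota$ embeds $\Upsilon/A=\Z^2$ in $\Pi_{k+1}$. So an element of the kernel lies in $A$, and is represented by $\lambda\cdot c\in\Phi'/\Phi''$ for some $\lambda\in\Z[\Z^2]$. In the module $\Phi_n^{(k+1)}/\Phi_n^{(k+2)}$ we then have
\[
\iota(\lambda)\cdot u_{2k+2}\in2\,\Z[\Pi_{k+1}]\cdot u_{2k+2}.
\]
By Lemma~\ref{Lem::Free}, the coefficients of $\iota(\lambda)$ are even. These are the coefficients of $\lambda$, so $\lambda\cdot c$ is trivial in $A$.

Hence $\widetilde R=\Z[\widetilde\Upsilon]$ contains $R$ and is free as a right $R$-module. Consider
\[
J\colon\widetilde R^2\to\widetilde R^n,\qquad J(a,b)=a\,\partial u_{2k}+b\,\partial u_{2k+1}.
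\]
The chain rule says that $\partial\,\iota(g)=J(\partial g)$ for $g\in\Phi$. The elements $u_1,\ldots,u_{2k}$ have infinite order in $\Pi_{k+1}$, and hence in $\widetilde\Upsilon$. By Lemma~\ref{Lem::Indep}, the map $J$ is injective and remains so modulo $3$. It follows that $T(\operatorname{coker}J)=0$, and that $J$ induces an exact sequence
\[
0\to\widetilde R\otimes_RN_\Gamma\to N_\Delta\to\operatorname{coker}J\to0 .
\]
As an abelian group, the first term is a direct sum of copies of $N_\Gamma$, one of which is $1\otimes N_\Gamma$. So $N_\Gamma\to N_\Delta$ is injective, and $T(N_\Delta)=0$ if and only if $T(N_\Gamma)=0$.

By Lemma~\ref{Lem::Crowell}, this proves the claim about torsion. It also shows that $\Gamma\to\Delta$ is injective on $\Gamma''$. Since the induced map $\Upsilon\to\widetilde\Upsilon$ is injective as well, so is $\Gamma\to\Delta$.
\end{proof}

\section{The Proofs of Theorems~\ref{ThmA} and~\ref{ThmB}}
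Fix $n\geq2$ and $d\geq3$, and let $\iota$ be as in Section~\ref{Sec::Raise}. For a clopen set $U$, write $\Delta_U=\Gamma_{n,d}(\iota(r_U))$. By Proposition~\ref{Prop::Raise}, the map $\iota$ embeds $\Gamma_U$ in $\Delta_U$.

\begin{proof}[Proof of Theorem~\ref{ThmA}]
Choose $U$ as in Lemma~\ref{Lem::SFT}(1), and let $r=\iota(r_U)$. Given a clopen set $C$, we can compute the word $\iota(w_C)$. By Proposition~\ref{Prop::Main}(1), this word is trivial in $\Delta_U=\Gamma_{n,d}(r)$ if and only if $C\cap\Sigma_U=\emptyset$. A solution to the word problem in $\Gamma_{n,d}(r)$ would therefore contradict the choice of $U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmB}]
Choose the sets $U_i$ as in Lemma~\ref{Lem::SFT}(2), and let $s=\iota(r_\Omega)$ and $s_i=\iota(r_{U_i})$. Proposition~\ref{Prop::Main}(2) says that
\[
\Phi^{(3)}\ncl{r_\Omega}=\Phi^{(3)}\ncl{r_{U_i},w_\Omega}.
\]
Applying $\iota$, which maps $\Phi^{(3)}$ into $\Phi_n^{(d)}$, we obtain
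\begin{equation}\label{Eq::Quotient}
\Delta_\Omega=\Delta_{U_i}\big/\ncl{\iota(w_\Omega)}.
\end{equation}
A homomorphism from $\Delta_{U_i}$ to a finite group restricts to one from $\Gamma_{U_i}$, so it kills $\iota(w_\Omega)$ by Proposition~\ref{Prop::Main}(3). Hence the quotient map $\Delta_{U_i}\to\Delta_\Omega$ induces an isomorphism of profinite completions. This proves (1).

By Proposition~\ref{Prop::Main}(1) and (2), for any clopen set $U$ we have
\[
\Sigma_U=\emptyset\iff w_\Omega=1\text{ in }\Gamma_U\iff T(\Gamma_U'')=0 .
\]
If $\Sigma_{U_i}$ is empty, then (\ref{Eq::Quotient}) gives $\Delta_{U_i}=\Delta_\Omega$. If it is non-empty, then $\Delta_{U_i}^{(d-1)}$ contains an element of order $3$, by Proposition~\ref{Prop::Raise}. The group $\Delta_\Omega^{(d-1)}$ contains no such element, by the same proposition and the fact that $\Sigma_\Omega=\emptyset$. So in this case the two groups are not isomorphic, and $\iota(w_\Omega)$ is a non-trivial element of $\Delta_{U_i}$ which dies in every finite quotient.

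We conclude that $\Gamma_{n,d}(s_i)\cong\Gamma_{n,d}(s)$ if and only if $\Sigma_{U_i}=\emptyset$. No algorithm decides the latter, which proves (2).
\end{proof}

\end{document}
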